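\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\dens}{\operatorname{dens}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Wr}{\operatorname{Wr}}

\title[The spectrum of a zero-free entire function]{The spectrum of a zero-free entire function. Fabry gaps and the Fej\'er--P\'olya conjecture}
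\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The spectrum of a power series is the set of exponents of its nonzero terms. We prove the conjecture of Fej\'er and P\'olya that a transcendental entire function whose spectrum has density zero takes every complex value infinitely often. No growth restriction is imposed. Such a function has no finite Borel exceptional value either. For an entire function with finitely many zeros we determine the upper density of the spectrum exactly. We also bound the zero-free radius of a series with sparse spectrum, with the optimal density threshold. The proofs rest on the arithmetic structure of saddles of equal height in the logarithmic landscape of Cauchy's coefficient integral.
\end{abstract}
\maketitle
\setcounter{tocdepth}{2}
\begingroup\small\tableofcontents\endgroup

\section{Introduction}\label{sec:intro}
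Picard's theorem allows a transcendental entire function to have one finite value that is taken only finitely often. Fej\'er \cite{Fejer} discovered in 1908 that large gaps in the Taylor series prevent a value from being omitted.

This paper shows that an exceptional value is already impossible when the exponents of the series have density zero. The reason is that the Taylor coefficients of a function with finitely many zeros cannot vanish on a set of positive lower density, unless a rotational symmetry forces them to.

\subsection{The spectrum of a power series}
For \(f(z)=\sum_{m\ge0}a_mz^m\) we write \(a_m=[z^m]f\) and \(M(r,f)=\max_{|z|=r}|f(z)|\). The \emph{spectrum} of \(f\) and its counting function are
\[
 \Sp f:=\{m:a_m\ne0\},\qquad N_f(t):=\#\bigl(\Sp f\cap[0,t]\bigr).
\]
A transcendental entire function has \emph{Fabry gaps} if \(N_f(t)=o(t)\). If \(\Sp f=\{n_1<n_2<\cdots\}\), this means \(n_k/k\to\infty\). It has \emph{Fej\'er gaps} if the reciprocals of its positive exponents have a finite sum, which is a stronger condition.

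A set \(A\subseteq\Z\) is \emph{\(d\)-periodic} if \(A+d=A\). Its density \(\dens A\) is the proportion of residue classes modulo \(d\) that it contains.

\subsection{Fabry gaps and exceptional values}
Part~(i) of our first result is the Fej\'er--P\'olya conjecture; see \cite{Erdos} and \cite[Problem~2.13]{HL}. Part~(ii) answers the question about Borel exceptional values, understood in the classical sense, that accompanies it in \cite{HL}.

\begin{theorem}[No exceptional values]\label{thm:fabry}
Let \(f\) be a transcendental entire function with Fabry gaps, and let \(c\in\C\).

\smallskip\noindent
{\rm(i)} The function \(f-c\) has infinitely many zeros.

\smallskip\noindent
{\rm(ii)} The exponent of convergence of these zeros equals the order of \(f\), whether that order is finite or infinite.
\end{theorem}

\subsection{The exact density and the zero-free radius}
A transcendental entire function with finitely many zeros has the form \(Pe^g\), with \(P\) a polynomial and \(g(0)=0\). If \(g\) is a function of \(z^D\), the spectrum lies in \(\Sp P+D\Z\). As far as upper density is concerned, there is no other restriction.

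\begin{theorem}[The exact upper density]\label{thm:density}
Let \(f=Pe^g\), where \(P\) is a nonzero polynomial and \(g\) is a nonconstant entire function with \(g(0)=0\). Put \(D=\gcd\Sp g\). Then
\[
 \limsup_{t\to\infty}\frac{N_f(t)}t=\dens(\Sp P+D\Z).
\]
In particular, the spectrum of a zero-free entire function with \(f'(0)\ne0\) has upper density one.
\end{theorem}

The proof takes place in a finite disk. It therefore also gives a statement of Landau type, which applies in particular to polynomials of any degree.

\begin{theorem}[A bound for the zero-free radius]\label{thm:landau}
Let \(s\ge1\) be an integer, \(0<\eps<1/s\), and \(t_0>0\). There is \(R_*=R_*(s,\eps,t_0)\) with the following property. If \(f(z)=1+z^s+O(z^{s+1})\) is holomorphic and zero-free in \(|z|<R\), and \(N_f(t)\le\eps t\) for all \(t\ge t_0\), then \(R\le R_*\).
\end{theorem}

\begin{remark}
The function \(e^{z^s}\) shows that the threshold \(1/s\) cannot be raised. Upper density cannot be replaced by lower density in Theorem~\ref{thm:density}; see Appendix~\ref{app:lower}. Theorem~\ref{thm:fabry} does not extend to deficient values, because Murai \cite{Murai} constructed an entire function with Fabry gaps for which \(0\) has Nevanlinna deficiency one.
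\end{remark}

\subsection{Short survey of earlier work on gap series}
Fej\'er \cite{Fejer} proved that an entire function with Fej\'er gaps takes every value, and Biernacki \cite{Biernacki} proved that it does so infinitely often. Murai \cite{Murai} showed that such a function has no finite deficient value. For Fabry gaps, P\'olya \cite{Polya} settled the case of finite order. Fuchs \cite[Theorem~1]{Fuchs} proved more in that case: for every \(\eps>0\), the minimum modulus on \(|z|=r\) exceeds \(M(r,f)^{1-\eps}\) outside a set of radii of logarithmic density zero. The new case of Theorem~\ref{thm:fabry} is thus that of infinite order. We know of no earlier result excluding a Picard value under the Fabry condition alone.

Our method starts from an idea of H\"agg and Shapiro \cite[Sections~2 and~3]{HS}, who study the zeros of \((P^n)^{(m)}\). They integrate over a contour that crosses the landscape \(\log|P(w)|-\alpha\log|w-z|\) at its connecting saddles. A single simple connecting saddle prevents the coefficient from vanishing. Among simple saddles, vanishing therefore needs a tie between critical heights. Ties are rare because the derivative of a critical height with respect to \(z\) determines the position of the saddle.

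In our problem the center of expansion is fixed, and only the index of the coefficient varies. The derivative of a critical height then determines only the modulus of the saddle, so ties can persist, as they do for \(e^{z^d}\). We show that persistent ties impose an integer recurrence on the arguments of the saddles. No theorem of \cite{HS} is used in the proofs.

Three classical ideas also enter. The local comparison with a monomial belongs to Wiman--Valiron theory \cite{Hayman}. Passing to progressions along which a sequence has a good analytic interpolation is the device behind the Skolem--Mahler--Lech theorem \cite{Lech}; here Dirichlet's approximation theorem replaces the \(p\)-adic argument. Finally, Section~\ref{sec:borel} is a quantitative form of Borel's theorem on sums of exponentials \cite{Borel}, treated with Wronskians as in Cartan's work on the disk \cite{Cartan}. We prove the versions that we need.

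\subsection{Structure of the paper}
Section~\ref{sec:landscape} describes the highest saddles and finds an approximate common denominator for their arguments. Section~\ref{sec:depleted} shows that a residue class containing many small coefficients contributes almost nothing to the function on a suitable circle. Section~\ref{sec:borel} gives the opposing lower bound. Section~\ref{sec:descent} combines the two estimates to divide \(f\) by a symmetric factor while keeping its spectrum sparse, and iterates this step to prove Theorems~\ref{thm:fabry}--\ref{thm:landau}. Appendix~\ref{app:lower} contains the example concerning lower density.

\section{The logarithmic landscape, its ridges and ties}\label{sec:landscape}

\subsection{Notation and standing assumptions}
Until the end of Subsection~\ref{sub:step}, \(L\) is a real number exceeding a sufficiently large absolute constant. The constants \(c,C>0\) and those implied by \(O\) are absolute, and \(o(\cdot)\) is uniform as \(L\to\infty\). We write \(\|t\|=\dist(t,\Z)\) and put
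\[
 \eta=L^{-1/100},\quad \delta=L^{-1/25},\quad \xi=L^{-1/4},\quad
 H=L^{1/3},\quad \lambda=L^{49/50},\quad \Pi=e^{L/1000}.
\]

An \emph{\(L\)-pair} consists of two functions \(P,g\), holomorphic near the closed unit disk, such that
\begin{equation}\label{eq:pair}
 g(0)=0,\qquad M(1,g)\le e^L,\qquad M(1-2\eta,g)\ge e^{L/2},\qquad M(1,P)\le e^{\Pi}.
\end{equation}
Writing \(f=Pe^g=\sum a_mz^m\), we call
\[
 \Lambda:=\{m\ge0:|a_m|>1\}
\]
the \emph{visible set} of the pair. The pair is \emph{\(\eps\)-sparse} if, for some \(t_1>0\),
\begin{equation}\label{eq:sparse}
 \#(\Lambda\cap[0,t])\le\eps t
\end{equation}
holds for all \(t\ge e^{L/4}\) outside \([t_1,Lt_1]\). Every \(L\)-pair is \(2\)-sparse. In this section and the next we fix an \(\eps\)-sparse \(L\)-pair with \(0<\eps\le2\).

The \emph{landscape} of the Cauchy integral for \(a_m\) is \(\Ree g(z)-m\log|z|\). Its saddles are the solutions of \(zg'(z)=m\).

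\subsection{An almost monomial scale}
\begin{lemma}[Choice of scale]\label{lem:scale}
There are positive numbers \(r_0,n,\nu\) with
\[
 e^{L/4}\le n\le e^{L/2},\qquad 1\le\nu\le L/\eta,\qquad r_0e^{H/\nu}\le1-2\eta,
\]
such that \eqref{eq:sparse} holds for \(\nu n\le t\le2\nu n\), and the function
\[
 U(w):=\frac1n\,g(r_0e^{w/\nu})=:e^w\beta(w)
\]
satisfies \(|\beta(w)|\le3\) for \(|\Ree w|\le H\) and \(\max_{y\in\R}|\beta(iy)|=1\).
\end{lemma}
\begin{proof}
The function \(B(t)=\log M(e^t,g)\) is convex on \((-\infty,0]\). Its right derivative satisfies \(B'\ge1\), since \(g(0)=0\). Wherever \(0\le B(t)\le L/2\), we have \(e^t\le1-2\eta\) by \eqref{eq:pair}, and hence \(B'(t)\le L/\eta\) by convexity.

The range of values \([L/4,L/2]\) contains at least \(L^{2/3}/17\) nonoverlapping intervals of length \(4H\). On their preimages \(\log B'\) increases by at most \(2\log L\) in total. So on all but \(O(H\log L)\) of the preimages, \(B'\) varies by a factor of at most \(1+1/H\).

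Take one of these good intervals, let \(B(t_*)\) be its midpoint, and put \(r_0=e^{t_*}\), \(n=e^{B(t_*)}\), \(\nu=B'(t_*)\). Every \(t\) with \(|t-t_*|\le H/\nu\) lies in the preimage and satisfies \(B(t)\le B(t_*)+\nu(t-t_*)+1\). This gives the bounds for \(\beta\). Two different good intervals give values of \(\nu n\) whose ratio is at least \(e^{4H}>2L\). For one of them, \([\nu n,2\nu n]\) misses \([t_1,Lt_1]\).
\end{proof}

The function \(U\) has period \(2\pi i\nu\). By Cauchy's estimates, for \(w=x+iy\) with \(|x|\le H/2\),
\begin{equation}\label{eq:slow}
 \beta',\beta''=O(1/H),\qquad U'=U+O(e^x/H),\qquad U''=U+O(e^x/H).
\end{equation}
Our contours will be circles, that is, vertical lines in the \(w\)-plane. Put
\[
 u(x):=\max_{y\in\R}\Ree U(x+iy).
\]
This function is convex by the three-circles theorem for \(e^g\).

\begin{lemma}[The maximal height]\label{lem:height}
For \(|x|\le2\log L\), both \(u(x)\) and \(\max_y|U(x+iy)|\) equal \((1+o(\xi))e^x\). For almost every such \(x\),
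\[
 u'(x)=(1+o(\xi))e^x,\qquad u''(x)\ge(1-\xi)e^x.
\]
\end{lemma}
\begin{proof}
Since \(\log L/H=o(\xi)\), formula \eqref{eq:slow} gives \(|\beta(x+iy)|\le1+o(\xi)\). Choose \(y_*\) with \(|\beta(iy_*)|=1\), and then \(y\) with \(|y-y_*|\le\pi\) and \(e^{iy}\beta(iy_*)=1\). Then \(U(x+iy)=(1+o(\xi))e^x\), which proves the first assertion.

A convex function has a second-order Taylor expansion almost everywhere. At such a point \(x\), let \(y\) be a maximizer. The function \(\Ree U(\cdot+iy)\) touches \(u\) from below at \(x\), so \(u'(x)=\Ree U'(x+iy)\) and \(u''(x)\ge\Ree U''(x+iy)\). Now apply \eqref{eq:slow}.
\end{proof}

\subsection{Ridges of saddles}
Put \(H_1=L^{3/10}=o(H)\). Suppose that \(|\Ree w_0|\le2\log L\) and \(|e^{-w_0}U'(w_0)|\ge1/3\). By \eqref{eq:slow}, \(U'\) has no zeros in \(|w-w_0|\le10H_1\), and in that disk
\begin{equation}\label{eq:univalent}
 \log U'(w)=\log U'(w_0)+w-w_0+o(1),\qquad (\log U')'=1+o(1).
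\end{equation}
In particular, each branch of \(\log U'\) is univalent there.

This applies to every point \(v\) of
\[
 \mathcal V:=\{v:U'(v)=1,\ |\Ree v|\le1\}.
\]
Inverting the branch that vanishes at \(v\), we obtain a holomorphic function \(\Psi_v\) on \(|\sigma|\le4H_1\) with
\[
 \Psi_v(0)=v,\qquad U'(\Psi_v(\sigma))=e^\sigma,\qquad
 \Psi_v(\sigma)=v+\sigma+o(1),\qquad \Psi_v'=1+o(1).
\]
If \(v,v'\in\mathcal V\) and \(|v-v'|\le H_1\), then for some integer \(l\),
\begin{equation}\label{eq:sheets}
 v'=v+2\pi il+o(1),\qquad \Psi_{v'}(\sigma)=\Psi_v(\sigma+2\pi il)\quad(|\sigma|\le H_1).
\end{equation}
The imaginary parts of distinct points of \(\mathcal V\) therefore differ by at least \(6\). Modulo the period, \(\mathcal V\) has at most \(2\nu\le L^2\) points.

Write \(F^*(\sigma)=\overline{F(\bar\sigma)}\) and put \(\chi_v=(\Psi_v+\Psi_v^*)/2\). Then \(\chi_v'=1+o(1)\), and \(\chi_v\) has a holomorphic inverse
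\[
 \sigma_v(x)=x-\Ree v+o(1)\qquad(x\in\C,\ |x|\le2H_1),
\]
which is real for real \(x\). For real \(x\) we have \(\Psi_v(\sigma_v(x))=x+iy_v(x)\) with \(y_v(x)\) real. We call this curve the \emph{ridge} of \(v\). On it \(U'\) is positive, so each of its points is a saddle of the landscape with real index \(\nu ne^{\sigma_v(x)}\).

The \emph{height} of the ridge is \(h_v(x):=\Ree U(x+iy_v(x))\). It extends holomorphically to \(|x|\le2H_1\) as \(\frac12\bigl(U\circ\Psi_v+(U\circ\Psi_v)^*\bigr)\circ\sigma_v\). Since \(|\beta|\le3\) and \((U\circ\Psi_v)'=e^\sigma\Psi_v'\), the extension satisfies
\begin{equation}\label{eq:height-derivative}
 e^{-x}h_v(x)=O(1),\qquad h_v'(x)=e^{\sigma_v(x)}.
\end{equation}

Let \(\mathcal X=[-\log L,0]\) and \(\tau=n^{-1/4}\). A point \(v\in\mathcal V\) is \emph{leading} at \(x\in\mathcal X\) if \(h_v(x)\ge u(x)-\tau\). The leading ridges play the part of the connecting saddles of \cite{HS}. Define
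\[
 \mathcal E_x:=\{\theta\in\R/2\pi\Z:\Ree U(x+i\nu\theta)\ge u(x)-\tau\}.
\]

\begin{lemma}[Concentration at the leading ridges]\label{lem:concentration}
For \(x\in\mathcal X\), every point of \(\mathcal E_x\) is within \(n^{-1/9}\) of \(y_v(x)/\nu\) for some \(v\) leading at \(x\).
\end{lemma}
\begin{proof}
Let \(w=x+iy\) satisfy \(\Ree U(w)\ge u(x)-\tau\). Lemma~\ref{lem:height} and \eqref{eq:slow} give \(U'(w)=(1+o(1))e^x\). Apply \eqref{eq:univalent} at \(w\), with the branch for which \(\log U'(w)=x+o(1)\). This branch vanishes at a point \(v=iy+o(1)\) of \(\mathcal V\), and \(y_v(x)=y+o(1)\).

The derivative \(\partial_y\Ree U=-\Imm U'\) vanishes on the ridge. Between \(w\) and the ridge, \(\partial_y^2\Ree U=-\Ree U''\le-e^x/2\). Hence
\[
 u(x)\ge h_v(x)\ge u(x)-\tau+\tfrac14e^x(y-y_v(x))^2.
\]
So \(v\) is leading, and \(|y-y_v(x)|\le2\sqrt{L\tau}\le n^{-1/9}\). Finally, \(\nu\ge1\).
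\end{proof}

\subsection{Equal heights force a common denominator}
Call \(v,v'\in\mathcal V\) \emph{tied} if the set \(\{x\in\mathcal X:|h_v(x)-h_{v'}(x)|\le\tau\}\) has measure at least \(L^{-5}\). Call \(x\in\mathcal X\) \emph{regular} if any two points leading at \(x\) are tied. There are at most \(L^4\) pairs modulo the period, so the nonregular points have measure at most \(1/L\). Put \(\varkappa=n^{-1/300}\).

\begin{lemma}[Ties extend to the complex domain]\label{lem:ties}
If \(v\) and \(v'\) are tied, then \(\sigma_v-\sigma_{v'}\) and \(\chi_v-\chi_{v'}\) are \(O(\varkappa)\) in the disk of radius \(L^{1/5}/2\) about the origin.
\end{lemma}
\begin{proof}
The function \(F(x)=e^{-x}(h_v(x)-h_{v'}(x))\) is \(O(1)\) in \(|x|\le2H_1\). It has modulus at most \(L\tau\) on a compact set \(E\subset\mathcal X\) of measure \(|E|\ge L^{-5}\). Let \(V\) be the Green potential, in that disk, of normalized Lebesgue measure on \(E\). Then
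\[
 V\le\log\frac{CH_1}{|E|}\le6\log L\quad\text{everywhere},\qquad
 V\ge\log\frac{cH_1}{L^{1/5}}\ge\frac{\log L}{11}\quad\text{for }|x|\le L^{1/5}.
\]
The harmonic measure of \(E\) is thus at least \(1/66\) in the smaller disk. There the two-constants theorem gives \(|F|\le C(L\tau)^{1/66}\le\varkappa\).

By \eqref{eq:height-derivative}, \(F+F'=e^{\sigma_v-x}-e^{\sigma_{v'}-x}\), and both exponents lie within \(o(1)\) of \([-1,1]\). Cauchy's estimate gives \(\sigma_v-\sigma_{v'}=O(\varkappa)\) for \(|x|\le L^{1/5}-1\). Both functions have derivative \(1+o(1)\), so the estimate passes to their inverses.
\end{proof}

There may be about \(L^{1.01}\) leading ridges. Dirichlet's theorem applied to all their arguments would allow a denominator larger than \(n\), which is useless. Ties reduce the number of independent arguments to \(O(L^{0.96})\).

\begin{proposition}[A common denominator]\label{prop:denominator}
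Let \(x\in\mathcal X\) be regular, and let \(d_1\le L^4\) be a positive integer. There is a positive multiple \(q\) of \(d_1\) such that
\[
 q\le\exp(L^{0.97}),\qquad \|q\theta/2\pi\|\le1/L\quad(\theta\in\mathcal E_x).
\]
\end{proposition}
\begin{proof}
Put \(b=\lceil L^{1/20}\rceil\). Cover \([0,2\pi\nu)\) by at most \(2\pi\nu/b^2+1\) \emph{blocks} of length \(b^2\), and divide each block into \(b\) \emph{cells} of length \(b\). Assign the leading points with \(0\le\Imm v<2\pi\nu\) to cells by their imaginary parts. We claim that each block has at most \(2b\) real \emph{generators} with the following property: for every leading \(v\) in the block, \(y_v(x)\) is within \(O(b^6\varkappa)\) of an integer combination of the generators with coefficients \(O(b^4)\).

If no cell of the block contains three leading points, the numbers \(y_v(x)\) themselves serve as generators. Otherwise take leading points \(v_0,v_1,v_2\) in one cell, ordered by imaginary part. Put \(\Psi=\Psi_{v_0}\), and let \(T\) be the shift \(TF(\sigma)=F(\sigma+2\pi i)\). By \eqref{eq:sheets}, there are integers \(0<l_1<l_2\le b\) with
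\[
 \Psi_{v_j}=T^{l_j}\Psi,\qquad \Psi_{v_j}^*=T^{-l_j}\Psi^*\qquad(j=1,2).
\]
Lemma~\ref{lem:ties} gives \((T^{l_j}-1)\Psi+(T^{-l_j}-1)\Psi^*=O(\varkappa)\). Applying \(T^{l_j}\), we obtain
\[
 (T^{l_j}-1)(T^{l_j}\Psi-\Psi^*)=O(\varkappa)\qquad(j=1,2).
\]
Apply \(T^{l_2}-1\) to the first relation and \(T^{l_1}-1\) to the second, and subtract. The function \(\Psi^*\) cancels. After a further shift by \(T^{-l_1}\) we have, for \(|\sigma|\le L^{1/5}/3\),
\begin{equation}\label{eq:recurrence}
 Q(T)\Psi=O(\varkappa),\qquad Q(X):=(X^{l_1}-1)(X^{l_2}-1)(X^{l_2-l_1}-1).
\end{equation}

Set \(Y_l=\Imm\Psi(\sigma_{v_0}(x)+2\pi il)\) for \(|l|\le2b^2\). By \eqref{eq:recurrence}, this sequence satisfies the recurrence with characteristic polynomial \(Q\), up to errors \(O(\varkappa)\). The polynomial \(Q\) has degree \(2l_2\), its reversal is \(-Q\), and the moduli of its coefficients have sum at most \(8\). The \(l\)th Taylor coefficient of \(1/Q\) is an integer of modulus at most \((l+1)^2\). Solving the recurrence forwards and backwards therefore gives
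\[
 Y_l=\sum_{0\le j<2l_2}c_{l,j}Y_j+O(b^6\varkappa),\qquad c_{l,j}\in\Z,\quad c_{l,j}=O(b^4)\qquad(|l|\le b^2).
\]
Any leading \(v\) in the block has \(\Psi_v=T^l\Psi\) with \(|l|\le b^2\). It is tied to \(v_0\), so \(\sigma_v(x)=\sigma_{v_0}(x)+O(\varkappa)\) and \(y_v(x)=Y_l+O(\varkappa)\). This proves the claim, with generators \(Y_0,\dots,Y_{2l_2-1}\).

There are \(O(\nu/b+b)=O(L^{0.96})\) generators in all. By Dirichlet's theorem, some positive integer \(q'\le\exp(O(L^{0.96}\log L))\) satisfies \(\|q'd_1Y/2\pi\nu\|\le L^{-2}\) for every generator \(Y\). Put \(q=q'd_1\). For \(\theta\in\mathcal E_x\), Lemma~\ref{lem:concentration} gives
\[
 \|q\theta/2\pi\|=O\bigl(b^5L^{-2}+qb^6\varkappa+qn^{-1/9}\bigr).
\]
This is at most \(1/L\), because \(n\ge e^{L/4}\).
\end{proof}

\section{Depleted residue classes}\label{sec:depleted}
We choose a circle on which all significant Taylor terms lie in a short window where \(\Lambda\) is sparse. The common denominator then allows us to interpolate the coefficients along each residue class.

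\subsection{The circle and its window}
\begin{lemma}[A sparse window]\label{lem:window}
There is a regular point \(x\in\mathcal X\) at which \(u'(x)=(1+o(1))e^x\) exists and
\begin{equation}\label{eq:quadratic}
 u(x+t)\le u(x)+u'(x)t+Lt^2\qquad(|t|\le1),
\end{equation}
and for which the \emph{window} \([m_0-n^{2/3},m_0+n^{2/3}]\), where \(m_0=\nu nu'(x)\), contains at most \(2\eps(1+3\xi)n^{2/3}\) elements of \(\Lambda\).
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:height}, the positive measure \(\mathrm du'\) has mass \(O(1)\) on \([-\log L-1,1]\). The Hardy--Littlewood maximal inequality shows that, outside a set of \(x\in\mathcal X\) of measure \(O(1/L)\), it gives mass at most \(Lt\) to \([x-t,x+t]\) for all \(0<t\le1\). This implies \eqref{eq:quadratic}. Hence all the requirements except the last hold on a set \(\mathcal X_0\subseteq\mathcal X\) with \(\int_{\mathcal X_0}e^x\dd x=1-O(1/L)\).

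Let \(\Delta(m)\) be the number of elements of \(\Lambda\) within \(n^{2/3}\) of \(m\), divided by \(2n^{2/3}\). The function \(m(x)=\nu nu'(x)\) is increasing and positive on \(\mathcal X\), and does not exceed \(m_1:=(1+\xi)\nu n-n^{2/3}\). Lemmas~\ref{lem:scale} and~\ref{lem:height} give
\[
 (1-\xi)\nu n\int_{\mathcal X_0}\Delta(m(x))e^x\dd x
 \le\int_{\mathcal X}\Delta(m(x))m'(x)\dd x
 \le\int_0^{m_1}\Delta(m)\dd m\le\eps(1+\xi)\nu n.
\]
So \(\Delta(m(x))\le\eps(1+3\xi)\) for some \(x\in\mathcal X_0\).
\end{proof}

Fix this \(x\), and put
\[
 r=r_0e^{x/\nu},\qquad M=M(r,e^g)=e^{nu(x)},\qquad \mathcal E=\mathcal E_x.
\]
Then \(M\ge e^{n/(2L)}\) and \(m_0>n^{2/3}\). Also \(e^{-L}\le r\le1-2\eta\), where the lower bound follows from Schwarz's lemma and \(M(r,g)\ge1\). By the definition of \(\mathcal E\),
\begin{equation}\label{eq:off-ridges}
 |e^{g(re^{i\theta})}|\le Me^{-n^{3/4}}\qquad(\theta\notin\mathcal E).
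\end{equation}

\subsection{Interpolation along a progression}
Given \(d_1\le L^4\), take \(q\) from Proposition~\ref{prop:denominator}, and put \(\ell=n^{2/3}/q\ge n^{3/5}\) and \(\omega=e^{2\pi i/q}\). A residue class modulo \(q\) is \emph{depleted} if at least \(\xi\ell\) of its members in the window lie outside \(\Lambda\).

\begin{proposition}[Depleted classes are negligible]\label{prop:depleted}
\leavevmode

\noindent
{\rm(i)} The proportion of classes modulo \(q\) that are not depleted is at most \(\eps+10\xi\). Every class disjoint from \(\Lambda\) is depleted.

\smallskip\noindent
{\rm(ii)} If the class of \(a\) is depleted, then
\begin{equation}\label{eq:relation}
 \Bigl|\sum_{j=0}^{q-1}\omega^{-aj}f(\omega^jz)\Bigr|\le Me^{-n^{1/4}}\qquad(|z|\le r).
\end{equation}
\end{proposition}
\begin{proof}
Each class has at least \(2\ell-1\) members in the window. If it is not depleted, at least \(2(1-\xi)\ell\) of them lie in \(\Lambda\). Part~(i) follows from Lemma~\ref{lem:window}.

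For (ii), put \(c_m=a_mr^m/M\). The sum in \eqref{eq:relation} equals \(q\sum_{m\equiv a}a_mz^m\), so it suffices to bound \(q\sum_{m\equiv a}|c_m|\) by \(e^{-n^{1/4}}\).

For \(m\) outside the window, take \(t=\pm n^{-2/5}\) with the sign of \(m-m_0\). Cauchy's inequality at radius \(re^{t/\nu}\) and \eqref{eq:quadratic} give
\[
 |c_m|\le\exp\bigl(\Pi+Ln^{1/5}-|m-m_0|n^{-2/5}/\nu\bigr).
\]
Since \(\Pi\le n^{1/250}\) and \(\frac23-\frac25>\frac14\), these terms have sum at most \(e^{-2n^{1/4}}\).

Now consider the window. For \(\theta\in\mathcal E\), let \(\vartheta(\theta)\) be the representative of \(q\theta\) modulo \(2\pi\) with \(|\vartheta(\theta)|\le2\pi/L\). The entire function
\[
 F(\zeta)=\frac1{2\pi M}\int_{\mathcal E}f(re^{i\theta})e^{-ia\theta-i\zeta\vartheta(\theta)}\dd\theta
\]
satisfies \(|F(\zeta)|\le\exp(\Pi+2\pi|\Imm\zeta|/L)\). By \eqref{eq:off-ridges}, we have \(|F(l)-c_{a+ql}|\le\exp(\Pi-n^{3/4})\) for integers \(l\) with \(a+ql\ge0\).

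The window corresponds to \(|l-l_0|\le\ell\), where \(l_0=(m_0-a)/q\). It contains \(J=\lceil\xi\ell\rceil\) integers \(l\) with \(|c_{a+ql}|\le1/M\), and at these nodes \(|F(l)|\le2\exp(\Pi-n^{3/4})\). Interpolate \(F\) at the nodes. Each Lagrange basis polynomial has modulus at most \((2\ell)^J\) on \([l_0-\ell,l_0+\ell]\). Hermite's remainder formula on the circle \(|\zeta-l_0|=5\ell\) then gives, on this interval,
\[
 |F|\le2J(2\ell)^Je^{\Pi-n^{3/4}}+2\cdot2^{-J}e^{\Pi+10\pi\ell/L}\le e^{-2\sqrt n}.
\]
Here we used \(n^{3/5}\le\ell\le n^{2/3}\) and \(1/L=o(\xi)\). Thus \(|c_m|\le e^{-\sqrt n}\) for every \(m\equiv a\) in the window. Summing proves~(ii).
\end{proof}

\section{A lower bound for sums of exponentials}\label{sec:borel}
We show that a relation as accurate as \eqref{eq:relation} cannot hold between substantially different exponentials. The number of terms may exceed \(L\), so an induction that removes one term at a time would lose too much. Instead we split off a definite proportion of the terms at each step.

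Put \(\rho=1-\eta\). Let \(K\subset K'\subset K_1\subset K_2\) be the closed disks about the origin with radii \(\rho-\delta\), \(\rho-3\delta/4\), \(\rho-\delta/2\) and \(\rho-\delta/4\). We write \(\mathfrak g\) for the Green function of the interior of \(K_2\).

\subsection{A minimum modulus estimate}
\begin{lemma}[Logarithms and logarithmic derivatives]\label{lem:minimum}
Let \(S\ge1\), and let \(\phi\) be holomorphic near \(K_2\), with \(\max_{K_2}|\phi|\le e^S\) and \(\max_{K_1}|\phi|\ge e^{-S}\). Then \(\phi\) has at most \(LS\) zeros in \(K_1\), and the area integral of \(\bigl|\log|\phi|\bigr|+|\phi'/\phi|\) over \(K_1\) is at most \(LS\). If \(z\in K_1\) has distance at least \(t\in(0,1]\) from the zeros in \(K_2\), then \(|\phi'(z)/\phi(z)|\le LS/t\).
\end{lemma}
\begin{proof}
Let \(\varrho\) be the radius of \(K_2\) and \(\mathfrak p\) its Poisson kernel. The Poisson--Jensen formula reads
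\[
 S-\log|\phi(z)|=\int\mathfrak p(z,\zeta)\dd\mu(\zeta)+\sum_a\mathfrak g(z,a),
\]
where \(\mu\ge0\) and \(a\) runs over the zeros inside \(K_2\). For \(z\in K_1\) we have \(\mathfrak p\ge c\delta\) and \(\mathfrak g(z,a)\ge c\delta(\varrho-|a|)\). Evaluating at a maximum point of \(|\phi|\) on \(K_1\) gives
\[
 \mu(\partial K_2)+\sum_a(\varrho-|a|)\le CS/\delta.
\]
On \(K_1\) we also have \(\mathfrak p+|\nabla\mathfrak p|\le C\delta^{-2}\) and \(|\nabla\mathfrak g(z,a)|\le C(\varrho-|a|)/(\delta|z-a|)\). The area integral of \(\mathfrak g(\cdot,a)\) is at most \(C(\varrho-|a|)\). All the assertions follow, since \(C\delta^{-3}\le L\).
\end{proof}

\subsection{Splitting the Wronskian}
\begin{proposition}[A quantitative Borel theorem]\label{prop:borel}
Let \(1\le k\le L^2\) and \(\Theta\ge L^{10}\). Let \(p_j,G_j\), \(1\le j\le k\), be holomorphic in \(|z|<\rho\), and suppose that
\[
 |G_j|\le e^L,\qquad |p_j|\le e^\Theta,\qquad \max_K|p_j|\ge e^{-\Theta},\qquad
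 \max_K|G_i'-G_j'|\ge\Theta e^{3\lambda}\quad(i\ne j).
\]
Then every closed disk \(K_0\subset K\) of radius \(e^{-3L}\) and center \(z_0\) satisfies
\[
 \max_{K_0}\Bigl|\sum_jp_je^{G_j}\Bigr|\ge\exp(-\Theta e^{2\lambda})\max_j|e^{G_j(z_0)}|.
\]
\end{proposition}
\begin{proof}
For \(I\subseteq\{1,\dots,k\}\) put
\[
 W_I=\Wr\bigl(p_je^{G_j}:j\in I\bigr)\prod_{j\in I}e^{-G_j},\qquad W_\varnothing=1.
\]
Signs play no role. On a disk of radius \(e^{-2L}\) centered in \(K_2\), each \(G_j\) varies by at most \(1\). Cauchy's estimate gives \(|(p_je^{G_j})^{(l)}e^{-G_j}|\le e^{2\Theta}\) on \(K_2\) for \(l<k\). Hence
\begin{equation}\label{eq:W-upper}
 |W_I|\le k!\,e^{2k\Theta}\le e^{L^3\Theta}\qquad\text{on }K_2.
\end{equation}

Put \(\kappa=L^{-1/9}\), \(t_*=\lceil2\kappa^{-1}\log L\rceil\) and \(S_t=L^{3+20t}\Theta\). Then \((1-\kappa)^{-t_*}\ge k\) and \(S_{t_*+1}\le\Theta e^\lambda\). We prove by induction on \(t\le t_*\) that
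\begin{equation}\label{eq:W-lower}
 \max_{K_1}|W_I|\ge e^{-S_t}\qquad\text{whenever }|I|\le(1-\kappa)^{-t}.
\end{equation}
For \(|I|\le1\) this follows from the hypotheses. Assume it for some \(t<t_*\), and let \(2\le|I|\le(1-\kappa)^{-t-1}\).

\smallskip\noindent
\emph{Choice of a splitting.}
Put \(\phi_{ij}=G_i'-G_j'\) and \(\Gamma=\Theta e^{2\lambda}\). For \(i\ne j\), the subharmonic function \(\log|\phi_{ij}|\) is at most \(2L\) on \(K_2\), and it exceeds \(\log(2k\Gamma)+\lambda/2\) at some point of \(K\). Apply the submean inequality on the disk of radius \(\delta/4\) about that point. It shows that \(|\phi_{ij}|\ge2k\Gamma\) on a subset of \(K'\) of area at least \(c\delta^2\lambda/L=cL^{-1/10}\).

By Lemma~\ref{lem:minimum} with \(S=2L\), the functions \(\phi_{ij}\) have at most \(2L^6\) zeros in \(K_1\) altogether. The disks of radius \(L^{-4}\) about these zeros have total area \(O(L^{-2})\). By averaging, some \(z_1\in K'\) outside these disks satisfies \(|\phi_{ij}(z_1)|\ge2k\Gamma\) for at least a proportion \(2\kappa\) of the pairs in \(I\). Let \(\Omega\subset K_1\) be the disk of radius \(L^{-7}\) about \(z_1\). The same lemma gives \(|\phi_{ij}'/\phi_{ij}|\le4L^6\) on \(\Omega\), so \(|\phi_{ij}|\ge|\phi_{ij}(z_1)|/2\) there.

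Join \(i,j\in I\) by an edge when \(|\phi_{ij}(z_1)|<2\Gamma\). Within a component of this graph, \(|\phi_{ij}(z_1)|<2k\Gamma\). If the largest component has \(s\) elements, it follows that \((|I|-s)(|I|-1)\ge2\kappa\binom{|I|}2\), that is, \(s\le(1-\kappa)|I|\). If \(s\ge|I|/3\), let \(I'\) be that component. Otherwise let \(I'\) be a union of components with between \(|I|/3\) and \(2|I|/3\) elements. Put \(I''=I\setminus I'\). Both sets have at most \((1-\kappa)^{-t}\) elements, and
\begin{equation}\label{eq:cross}
 |\phi_{ij}|\ge\Gamma\quad\text{on }\Omega\qquad(i\in I',\ j\in I'').
\end{equation}

\smallskip\noindent
\emph{Joining the two parts.}
Enumerate \(I'=\{i_1,i_2,\dots\}\) and \(I''=\{j_1,j_2,\dots\}\). Write \(W_{a,b}\) for the normalized Wronskian of the set \(\{i_1,\dots,i_a,j_1,\dots,j_b\}\). Jacobi's identity \(\Wr(\mathbf F,F_1,F_2)\Wr(\mathbf F)=\Wr\bigl(\Wr(\mathbf F,F_1),\Wr(\mathbf F,F_2)\bigr)\) gives
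\begin{equation}\label{eq:jacobi}
 \frac{W_{a,b}W_{a-1,b-1}}{W_{a,b-1}W_{a-1,b}}
 =\pm\Bigl(\phi_{i_aj_b}+\frac{W_{a,b-1}'}{W_{a,b-1}}-\frac{W_{a-1,b}'}{W_{a-1,b}}\Bigr).
\end{equation}
We show by induction on \(a+b\) that \(\max_{K_1}|W_{a,b}|\ge e^{-S_{t+1}}\). If \(ab=0\), the stronger bound \(e^{-S_t}\) holds by \eqref{eq:W-lower}.

Let \(a,b\ge1\). There are at most \(L^4\) functions \(W_{a',b'}\) with \(a'\le a\), \(b'\le b\) and \((a',b')\ne(a,b)\). Lemma~\ref{lem:minimum} applies to each with \(S=S_{t+1}\), and to \(W_{a,0}\) and \(W_{0,b}\) with \(S=S_t\). So, outside a subset of \(K_1\) of area \(O(L^{-15})\), all of them are nonzero and
\[
 |W_{a',b'}'/W_{a',b'}|\le L^{20}S_{t+1}\le\Gamma/4,\qquad
 |W_{a,0}W_{0,b}|\ge\exp(-2L^{17}S_t).
\]
The disk \(\Omega\) has area \(\pi L^{-14}\), so it contains such a point. At that point, by \eqref{eq:cross}, the quotient \eqref{eq:jacobi} has modulus at least \(1\) for every index pair in \([1,a]\times[1,b]\). The product of these quotients telescopes to \(W_{a,b}/(W_{a,0}W_{0,b})\). Hence \(|W_{a,b}|\ge e^{-S_{t+1}}\) at the point. This completes both inductions.

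\smallskip\noindent
\emph{Conclusion.}
The function \(W=W_{\{1,\dots,k\}}\) therefore satisfies \(\max_{K_1}|W|\ge\exp(-\Theta e^\lambda)\). Suppose the proposition fails. Choose \(j\) maximizing \(|e^{G_j(z_0)}|\), and replace the \(j\)th column of the Wronskian by the sum of all columns. For \(|z-z_0|\le e^{-3L}/2\), Cauchy's estimate gives
\[
 |W(z)|\le k!\,e^{2k\Theta}\cdot k!\,(2e^{3L})^ke^{1-\Gamma}\le e^{-\Gamma/2}.
\]
The function \(\mathfrak g(\cdot,z_0)\) is at most \(4L\) outside this small disk, and at least \(c\delta^2\) on \(K_1\). The harmonic measure of the small disk in \(K_2\) is thus at least \(L^{-2}\) on \(K_1\). By \eqref{eq:W-upper} and the two-constants theorem,
\[
 \max_{K_1}\log|W|\le L^3\Theta-\Gamma/(2L^2)<-\Theta e^\lambda,
\]
a contradiction.
\end{proof}

\section{Removing symmetric factors; proof of Theorems~\ref{thm:fabry}--\ref{thm:landau}}\label{sec:descent}
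A single scale cannot produce a contradiction. For example, if \(Q\) is a high partial sum of \(e^z\) and \(d\) is much larger than \(\deg Q\), then \(Q(z)e^{z^d}\) is zero-free in a large disk and has sparse spectrum at high indices. Its spectrum is dense only at low indices. We reach the low indices by repeatedly dividing out factors like \(e^{z^d}\).

\subsection{One reduction step}\label{sub:step}
\begin{proposition}[Reduction]\label{prop:reduction}
For every \(L\)-pair \((P,g)\) there are a positive integer \(d\le L^2\) and a \(d\)-periodic set \(A\) with the following properties. Let \(\tilde g\) be obtained from \(g\) by deleting all terms whose exponents are divisible by \(d\).

\smallskip\noindent
{\rm(i)} \(M(1-2\eta,\tilde g)\le e^{L/2}\).

\smallskip\noindent
{\rm(ii)} \(\bigl|[z^m]Pe^{\tilde g}\bigr|(1-2\eta)^m\le e^{-L^2}\) for every \(m\notin A\).

\smallskip\noindent
{\rm(iii)} If \((P,g)\) is \(\eps\)-sparse, then \(\dens A\le\eps+\eta/2\).

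\smallskip\noindent
{\rm(iv)} If the visible set of \((P,g)\) lies in a \(d'\)-periodic set \(A'\) with \(d'\le L^2\), then \(A\subseteq A'\).
\end{proposition}
\begin{proof}
Write \(g=\sum\gamma_mz^m\), and for \(\alpha\ge0\) put \(\mathcal M_\alpha=\{m:|\gamma_m|\rho^m\ge e^\alpha\}\). Since \(|\gamma_m|\rho^m\le e^{L-\eta m}\), we have \(\mathcal M_\alpha\subset[1,L/\eta]\). Since \(M(1-2\eta,g)\le\eta^{-1}\max|\gamma_m|\rho^m\), the set \(\mathcal M_{L/3}\) is nonempty. As \(\alpha\) increases from \(0\) to \(L/3\), the integers \(\gcd\mathcal M_\alpha\le L^2\) form a chain under divisibility, so they change at most \(2\log_2L\) times. We can therefore choose \(\alpha\in[L/200,L/100]\) with
\[
 d:=\gcd\mathcal M_\alpha=\gcd\mathcal M_{\alpha+5\lambda}.
\]
Put \(\Theta=L^3e^\alpha\). No exponent of \(\tilde g\) belongs to \(\mathcal M_\alpha\), so
\[
 M(\rho,\tilde g)\le Le^\alpha/\eta+2/\eta\le\Theta/2.
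\]
This proves (i).

Let \(\tilde f=Pe^{\tilde g}\), and let \(\tilde f_a(z)=d^{-1}\sum_{\zeta^d=1}\zeta^{-a}\tilde f(\zeta z)\) be the part of its series with exponents congruent to \(a\) modulo \(d\). Then \(M(\rho,\tilde f_a)\le e^\Theta\). Define
\[
 A:=\{a\in\Z:\max_K|\tilde f_a|\ge e^{-\Theta}\}.
\]
Cauchy's inequality gives (ii).

Now let \((P,g)\) be \(\eps\)-sparse; we may assume \(\eps\le2\). Carry out the construction of Section~\ref{sec:depleted} with \(d_1=dd'\), where \(d'\le L^2\) is any positive integer. \emph{We claim that no class modulo \(q\) contained in \(A\) is depleted.} Both \(A\) and \(A'\) are \(q\)-periodic, so the claim and Proposition~\ref{prop:depleted}(i) imply (iii) and~(iv).

Suppose that the class of some \(a\in A\) is depleted. The function \(G=g-\tilde g\) is the average of \(g\) over rotations by \(d\)th roots of unity. It is invariant under these rotations, and \(|G|\le e^L\). For \(0\le j<q/d\) put
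\[
 G_j(z)=G(\omega^jz),\qquad p_j(z)=\omega^{-aj}\tilde f_a(\omega^jz).
\]
Since \(f=\tilde fe^G\), the sum in \eqref{eq:relation} equals \(d\sum_{0\le j<q/d}p_je^{G_j}\).

Choose \(z_*\) with \(|z_*|=r\) and \(|e^{g(z_*)}|=M\). Let \(K_0\) be the disk of radius \(e^{-3L}\) internally tangent to \(|z|=r\) at \(z_*\), and let \(z_0\) be its center. Then \(K_0\subset K\), and every rotation of \(g\) varies by at most \(1\) on \(K_0\). Put
\[
 \mathcal J=\{0\le j<q/d:\arg(\omega^jz_*)\in\mathcal E\}.
\]
This set contains \(0\). It has at most \(L^2\) elements by Lemma~\ref{lem:concentration}, because \(n^{-1/9}<\pi/q\). For \(j\notin\mathcal J\), formula \eqref{eq:off-ridges} gives \(|p_je^{G_j}|\le M\exp(2\Theta-n^{3/4})\) on \(K_0\). Also \(|e^{G_0(z_0)}|\ge Me^{-\Theta}\). Since \(n^{1/4}\ge e^{L/16}\), we have \(\Theta e^{2\lambda}=o(n^{1/4})\), and \eqref{eq:relation} yields
\begin{equation}\label{eq:too-small}
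 \max_{K_0}\Bigl|\sum_{j\in\mathcal J}p_je^{G_j}\Bigr|
 \le e^{-n^{1/4}/2}|e^{G_0(z_0)}|<\exp(-\Theta e^{2\lambda})|e^{G_0(z_0)}|.
\end{equation}

It remains to check that the \(G_j\) are separated. For distinct \(i,j\in\mathcal J\) we have \(\omega^{(i-j)d}\ne1\). By the choice of \(d\), some \(m\in\mathcal M_{\alpha+5\lambda}\) satisfies \(\omega^{(i-j)m}\ne1\), and then \(|[z^m](G_i-G_j)|\ge|\gamma_m|/q\). Using \(m\le L/\eta\), we obtain
\[
 \max_K|G_i'-G_j'|\ge\frac{e^{\alpha+5\lambda}}q\Bigl(1-\frac\delta\rho\Bigr)^m
 \ge\exp(\alpha+5\lambda-3L^{0.97})\ge\Theta e^{3\lambda}.
\]
Thus \eqref{eq:too-small} contradicts Proposition~\ref{prop:borel}, and the claim follows.
\end{proof}

\subsection{Iteration}
\begin{proposition}[Deleting prescribed exponents]\label{prop:iteration}
Fix a finite nonempty set \(\mathcal S\) of positive integers with least element \(s_0\), nonzero numbers \(\gamma_m\) for \(m\in\mathcal S\), and an entire function \(P\) with \(\log M(R,P)\le R^{s_0/2000}\) for large \(R\). Fix also \(0<\eps<\eps'\) and \(t_0>0\). The following holds for all \(R\) exceeding a bound that depends only on these data.

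Let \(g\) be holomorphic near \(|z|\le R\), with \(g(0)=0\) and \([z^m]g=\gamma_m\) for \(m\in\mathcal S\). Suppose that \(N_{Pe^g}(t)\le\eps t\) for \(t\ge t_0\). Then there is a series \(g_*\), obtained from \(g\) by deleting a set of terms that includes those with exponents in \(\mathcal S\), such that
\[
 \dens\bigl(\Lambda_*+(\gcd\mathcal S)\Z\bigr)\le\eps',\qquad
 \Lambda_*:=\{m:|[z^m]Pe^{g_*}|>1/R\}.
\]
\end{proposition}
\begin{proof}
Start with \(g_0=g\) and \(R_0=R\). While \(g_i\) has an exponent in \(\mathcal S\), put
\[
 L_i=\log M(R_i,g_i),\qquad \eta_i=L_i^{-1/100},\qquad R_{i+1}=(1-2\eta_i)R_i.
\]
If \(M(R_{i+1},g_i)<e^{L_i/2}\), set \(g_{i+1}=g_i\). Otherwise call the step \emph{proper}, and apply Proposition~\ref{prop:reduction} to the pair \((P(R_iz),g_i(R_iz))\) with \(L=L_i\). This gives \(d_i\) and \(A_i\), and we obtain \(g_{i+1}\) from \(g_i\) by deleting the exponents divisible by \(d_i\). In either case \(\log M(R_{i+1},g_{i+1})\le L_i/2\).

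We check that the steps are legitimate. As long as \(R_i\ge R/2\), Cauchy's inequality for a remaining exponent in \(\mathcal S\) gives \(L_i\ge\frac12s_0\log R\). Hence \(L_i\) is large, \(e^{L_i/4}\ge t_0\), and \(\log M(R_i,P)\le e^{L_i/1000}\). The geometric decrease of the \(L_j\) gives
\begin{equation}\label{eq:summable}
 \sum_{j\le i}\eta_j\le C\eta_i=O\bigl((\log R)^{-1/100}\bigr),
\end{equation}
so \(R_{i+1}\ge R/2\) as well. Since \(L_i\) is halved at each step and is bounded below, the process stops. Let \(g_*\) be its last function.

Put \(\Lambda_j=\{m:|[z^m]Pe^{g_j}|R_j^m>1\}\). If \(j'\) is the last proper step before step \(j\), then \(\Lambda_j\subseteq A_{j'}\) by Proposition~\ref{prop:reduction}(ii). For proper steps \(i<j\) we have
\begin{equation}\label{eq:nesting}
 d_i\le L_j^2\quad\Longrightarrow\quad A_j\subseteq A_i.
\end{equation}
Indeed, \(d_i\le L_{j'}^2\), so induction on \(j\) gives \(\Lambda_j\subseteq A_{j'}\subseteq A_i\). Then Proposition~\ref{prop:reduction}(iv) applies.

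Next put \(\eps_j=\eps+\sum_{i<j}\eta_i\). We show by induction that \(\dens A_j\le\eps_{j+1}\) at every proper step. At the first one, \(\Lambda_j\subseteq\Sp(Pe^g)\), and Proposition~\ref{prop:reduction}(iii) suffices. At a later one, choose a proper \(i<j\) with \(d_i\) minimal. No exponent smaller than \(d_i\) has been deleted, so \(Pe^{g_j}=Pe^g+O(z^{d_i})\) and
\[
 \#(\Lambda_j\cap[0,t])\le\eps t\qquad(t_0\le t<d_i).
\]
Also \(d_i\le d_{j'}\le L_{j'}^2\), so \(\Lambda_j\subseteq A_{j'}\subseteq A_i\) by \eqref{eq:nesting}. Therefore
\[
 \#(\Lambda_j\cap[0,t])\le\eps_jt+d_i\le(\eps_j+1/L_j)t\qquad(t\ge L_jd_i).
\]
The pair at step \(j\) is thus \((\eps_j+1/L_j)\)-sparse, with \(t_1=d_i\). Proposition~\ref{prop:reduction}(iii) gives \(\dens A_j\le\eps_{j+1}\). By \eqref{eq:summable}, all these densities are at most \(\eps'\) when \(R\) is large.

Finally, let \(i_1<\dots<i_l\) be the steps that delete an exponent in \(\mathcal S\); step \(i_l\) is the last step of the process. Their moduli are at most \(\max\mathcal S\). By \eqref{eq:nesting} and Proposition~\ref{prop:reduction}(ii),
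\[
 A_{i_1}\supseteq\dots\supseteq A_{i_l}\supseteq\Lambda_*.
\]
Using the periodicity of these sets from right to left, we obtain
\[
 A_{i_1}\supseteq\Lambda_*+d_{i_l}\Z+\dots+d_{i_1}\Z\supseteq\Lambda_*+(\gcd\mathcal S)\Z.
\]
The last inclusion holds because every element of \(\mathcal S\) is a multiple of one of these moduli. Since \(\dens A_{i_1}\le\eps'\), the proof is complete.
\end{proof}

\subsection{The main theorems}
\begin{proof}[Proof of Theorem~\ref{thm:density}]
The inclusion \(\Sp f\subseteq\Sp P+D\Z\) gives one inequality. If it were strict, there would be \(0<\eps<\eps'<\dens(\Sp P+D\Z)\) and \(t_0\) such that \(N_f(t)\le\eps t\) for \(t\ge t_0\). Choose \(s\ge\deg P\) so large that \(\mathcal S=\Sp g\cap[1,s]\) has greatest common divisor \(D\), and apply Proposition~\ref{prop:iteration}. Then \(g_*=O(z^{s+1})\), so \(Pe^{g_*}=P+O(z^{s+1})\). For large \(R\) this gives \(\Lambda_*\supseteq\Sp P\), contradicting the choice of \(\eps'\).
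\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:landau}]
Write \(f=e^g\) with \(g(z)=z^s+O(z^{s+1})\), and fix \(\eps'\in(\eps,1/s)\). If \(R\) is large in terms of \(s,\eps,t_0\), Proposition~\ref{prop:iteration} applies on \(|z|\le R/2\) with \(P=1\) and \(\mathcal S=\{s\}\). Since \(0\in\Lambda_*\), it gives \(1/s\le\eps'\), which is false.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fabry}]
The function \(f-c\) has Fabry gaps. If it had finitely many zeros, its spectrum would have positive upper density by Theorem~\ref{thm:density}. This proves (i).

The exponent of convergence never exceeds the order. Suppose it is smaller. Then \(f-c=Pe^g\), where \(g(0)=0\) and \(P\) has finite order \(\varrho\) less than the order of \(f\). If \(f\) has finite order, then \(g\) is a polynomial of degree greater than \(\varrho\). So \(f\to c\) along a ray, contrary to the theorem of Fuchs quoted in the introduction.

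If \(f\) has infinite order, then \(g\) is transcendental, and we may choose \(s\in\Sp g\) with \(s>2000\varrho\). Apply Proposition~\ref{prop:iteration} with \(\mathcal S=\{s\}\) and \(0<\eps<\eps'<1/s\). The first nonzero Taylor term of \(Pe^{g_*}\) is that of \(P\), so \(\Lambda_*\ne\varnothing\) for large \(R\). Hence \(1/s\le\eps'\), a contradiction. This proves (ii).
\end{proof}

\appendix
\section{A zero-free function with spectrum of lower density zero}\label{app:lower}
The hypothesis \(N_f(t)\le\eps t\) is needed at all large scales. Sparsity along a sequence of scales is compatible with an omitted value.

\begin{example}[Long gaps without zeros]
We construct polynomials \(g_j\) and integers \(N_j\), starting from \(g_1(z)=z\) and \(N_1=1\). Given \(g_j\), choose \(D_j>N_j\) so large that the \(D_j\)th partial sum \(s_j\) of \(e^{g_j}\) is zero-free in \(|z|\le j+1\) and satisfies \(|\log s_j-g_j|\le2^{-j}\) there. Then choose \(N_{j+1}>jD_j\) so large that the \(N_{j+1}\)th partial sum \(g_{j+1}\) of \(\log s_j\) is within \(2^{-j}\) of \(\log s_j\) in \(|z|\le j\).

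The \(g_j\) converge locally uniformly to an entire function \(g(z)=z+\cdots\). We have \(g_{j+1}=g_j+O(z^{D_j+1})\) and \(e^{g_{j+1}}=s_j+O(z^{N_{j+1}+1})\). Hence the zero-free function \(f=e^g\) also equals \(s_j+O(z^{N_{j+1}+1})\), and
\[
 \frac{N_f(N_{j+1})}{N_{j+1}}\le\frac{D_j+1}{jD_j}\longrightarrow0.
\]
Its spectrum has lower density zero and, by Theorem~\ref{thm:density}, upper density one.
\end{example}

\end{document}
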